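# Self-Correcting Quantum Memories with Non-Clifford Gates in Four Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A self-correcting memory is most useful when gates can be applied to the qubits it protects. Self-correction has recently been achieved in three dimensions, but combining it with a transversal non-Clifford gate has so far required five dimensions, or six for Pauli stabilizer codes. We show that four suffice, which is optimal for stabilizer codes. On the algebraic side, we construct for every $\ell\ge3$ local CSS codes in $\ell+1$ dimensions on which single-qubit gates implement a logical gate at level $\ell$ of the Clifford hierarchy. On the thermal side, we prove that their storage time is exponential in a power of their size below a fixed temperature. For a modified Hamiltonian with the same ground space, the gate is an exact symmetry and also acts correctly on thermal states.

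---

A quantum processor has to transform its data as well as keep them, and the structure that resists thermal noise also restricts the available gates. The overview in Ref. [1] pointed to the role of spatial dimension in both tasks: passive storage then needed four dimensions [2,3], and the proposed self-correcting computer needed six [4]. The storage problem has since been solved. Ref. [5] constructs a self-correcting memory in three dimensions, and Ref. [6] makes its capacity, distance and log-lifetime optimal up to polylogarithmic factors.

The problem of gates has remained open. There are two established approaches; Ref. [4] uses a six-dimensional color code with a transversal $T$ gate, and Ref. [7] reaches five dimensions with a non-Abelian model outside the Pauli stabilizer formalism. In the opposite direction, Ref. [8] proves that if a local stabilizer Hamiltonian in $D$ dimensions has a macroscopic energy barrier, then its locality-preserving logical gates lie in level $D-1$ of the Clifford hierarchy. Ref. [9] conjectures that self-correcting CSS codes with transversal non-Clifford gates exist in four dimensions, the least that this bound allows. Here we prove that conjecture and its analogue at every higher level.

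We use the thermal encoding of Refs. [3,5,10]. A *local bath* for a Hamiltonian $H$ in a cube of side $L$ is a Lindblad generator $\mathcal L$ with Hamiltonian part $H$ that leaves the Gibbs state $\rho_\beta$ invariant. Its jump operators $Y_a$ act on $O(1)$ qubits each and obey $\sum_a\|Y_a\|^2=O(L^D)$. Davies generators with single-qubit couplings are examples. We write $R_\ell=\mathrm{diag}(1,\mathrm e^{2\pi i/2^\ell})$.

**Theorem.** *Fix $\ell\ge3$ and $D=\ell+1$. There are constants $\beta_0,\eta>0$ and a family of CSS codes with $\ell$ logical qubits, in cubes of $\mathbb R^D$ of side $L\to\infty$, with checks of bounded diameter and a bounded density of qubits and checks, such that the following hold for large $L$.*

*(a) A tensor product $U$ of the gates $1,R_\ell,R_\ell^\dagger$ preserves the code space and acts on it as $\bar U=C^{\ell-1}Z$.*

*(b) The stabilizer Hamiltonian $H$ that counts violated checks has energy barrier at least $L^\eta$. A decoder defines a factorization $\mathcal H_{\rm log}\otimes\mathcal H_{\rm syn}$ in which $\rho_\beta=2^{-\ell}\,1\otimes\sigma_\beta$. For $\beta\ge\beta_0$, any local bath and any initial state $\rho\otimes\sigma_\beta$, the logical state at time $t$ satisfies*
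$$\|\rho(t)-\rho\|_1\le t\exp(-L^\eta).$$

*(c) There is a local commuting-projector Hamiltonian $H'$ on $\mathcal H_{\rm syn}$ with the same ground space and $[U,H']=0$. Take the bath and $\sigma_\beta$ to be those of $H'$, with $\beta\ge\beta_0$. If $U$ is applied at any $M$ instants in $[0,t]$, then*
$$\|\rho(t)-\bar U^M\rho\,\bar U^{-M}\|_1\le(t+M)\exp(-L^\eta).$$

For $\ell=3$, physical $T$ and $T^\dagger$ gates give a logical $CCZ$ in four dimensions. Together with Ref. [8], the theorem shows that $\ell+1$ is exactly the least dimension in which a stabilizer Hamiltonian can combine a macroscopic barrier with a locality-preserving gate strictly at level $\ell$.

The proof builds on several earlier ideas. Ref. [5] proposes iterating subdivision, thickening and degree reduction, and introduces the multiscale Peierls argument that we adapt. Thickening goes back to Ref. [11] and embedding by subdivision to Ref. [12]; Ref. [6] uses nested skeleta and the fact that thermal syndromes are locally stochastic. Our degree reduction extends that of layer codes [13], and we describe gates by cup products as in Ref. [14]. The main new ingredient is a version of each of the three operations that carries a multilinear gate along, with constants that do not deteriorate under iteration.

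We begin with the objects to be iterated. Chain complexes are over $\mathbb F_2$, and all constants may depend on $\ell$. A complex $A^0\xrightarrow{\delta}\cdots\xrightarrow{\delta}A^\ell$ comes with a basis of *cells*. We identify a vector $v$ with its support and write $|v|$ for its weight. The associated code has a qubit for each 1-cell, a check $X(\delta x)$ for each 0-cell $x$, and a check $Z(\delta^Tz)$ for each 2-cell $z$. We write $g\prec g'$ for the transitive closure of $g'\in\delta g$.

A *system* consists of complexes $A_1,\dots,A_\ell$ and a linear functional $\Phi$ on $A_1\otimes\cdots\otimes A_\ell$, supported in total degree $\ell$, with $\Phi\delta=0$. On 1-cocycles, $\Phi(a_1,\dots,a_\ell)$ then depends only on the cohomology classes. A *term* is a tuple of cells on which $\Phi=1$. Two cells are *adjacent* if one occurs in the coboundary of the other, or if they share a term. The *valence* is the maximum degree of this graph. A *placement* of range $r\ge1$ and density $q$ maps the cells to $\mathbb R^D$, with adjacent cells at most $r$ apart and at most $q$ cells in any unit ball.

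Whenever a construction produces cells of degree outside $[0,\ell]$, we discard them. This preserves $\Phi\delta=0$, because a tuple of nonnegative degrees summing to $\ell-1$ has its whole coboundary in the retained range.

A *retraction* from $A'$ to $A$ consists of chain maps $\pi:A'\to A$ and $\iota:A\to A'$, defined in degrees $0,1,2$, and a map $h$ of degree $-1$, such that
$$\pi\iota=1,\qquad 1+\iota\pi=\delta h+h\delta\quad\text{on }A'^1.\tag{1}$$
It identifies the groups $H^1$, and hence the logical qubits. Its *size* is the largest row or column weight of $\pi,\iota,h$. Its *cost* is the largest column weight of $\pi$ and $\iota^T$. Retractions compose, with homotopy $h'+\iota'h\pi'$. Transposition gives a retraction for the opposite Pauli type, with $\iota^T$ in the role of $\pi$. A retraction of systems is one for each $A_i$, with $\Phi'(\iota a_1,\dots,\iota a_\ell)=\Phi(a_1,\dots,a_\ell)$ on 1-cocycles.

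Two of our operations replace every cell by a patch. The cost of doing so is independent of the size of the patches.

**Lemma 1.** *Let $A$ have valence at most $w$. Let $A'=\bigoplus_gP_g$ be a complex with differential $d+\tau$, where each $(P_g,d)$ is a complex and $\tau P_g\subset\bigoplus_{g'\succ g}P_{g'}$. Suppose that the cohomology of $P_g$ has a distinguished class in degree $\deg g$, and otherwise only classes of degree at least 3. Suppose also that for $g'\in\delta g$, the component of $\tau$ from $P_g$ to $P_{g'}$ sends distinguished class to distinguished class.*

*Then $A'$ retracts to $A$ with cost at most $(w+1)^\ell$ and size at most $(w+1)^\ell\max_g\dim P_g$, and $\pi P_g\subset\mathrm{span}\{g'\succeq g\}$. If there are no other classes, $\pi$ is a chain map in all degrees.*

*Proof.* Split each patch into its cohomology and a contractible summand. This gives an inclusion $\hat\iota$, a projection $\hat\pi$ and a homotopy $\hat h$ with $\hat h\hat\iota=\hat\pi\hat h=\hat h^2=0$. Since $\hat h\tau$ is nilpotent, the homological perturbation lemma [15] states that
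$$\iota=\sum_{j\ge0}(\hat h\tau)^j\hat\iota,\qquad \pi=\sum_{j\ge0}\hat\pi(\tau\hat h)^j,\qquad h=\sum_{j\ge0}\hat h(\tau\hat h)^j$$
form a deformation retraction of $A'$ onto $\bigoplus_gH(P_g)$, with differential $\sum_j\hat\pi\tau(\hat h\tau)^j\hat\iota$.

In degrees at most 2 this space is $A$. The terms with $j\ge1$ lead from $g$ to cells of degree at least $\deg g+2$, so they cannot connect distinguished classes in consecutive degrees. The differential there is therefore $\delta$. If there are no other classes, this holds in all degrees. All the maps are triangular for $\preceq$, and a cell has at most $(w+1)^\ell$ cells above or below it. This gives the bounds. ∎

The first operation, thickening, supplies the protection. Let $I$ be the cochain complex of the path with vertices $0,\dots,m$ and edges $\xi_c=[c-1,c]$. It is a differential graded algebra under the cup product: functions multiply pointwise, $f\xi_c=f(c-1)\xi_c$ and $\xi_cf=f(c)\xi_c$. Let $J\subset I$ be the ideal of cochains that vanish at the vertices $0$ and $m$. Evaluation $\mathrm{ev}_c:I\to\mathbb F_2$ at a vertex and summation $\int:J\to\mathbb F_2$ over edges are chain maps. The cohomology of $I$ is spanned by $1$, and that of $J$ by any $\xi_c$.

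**Lemma 2.** *For every $m$ and every system of valence at most $w$, there is a system of valence at most $5^\ell(w+1)$ with retractions $(\pi_c,\iota_{c'},h_{cc'})$ onto it, for all $1\le c,c'\le m$, such that*
$$\sum_c|\pi_cv|\le|v|,\qquad\sum_c|\iota_c^Tv|\le|v|\qquad\text{for all }v.$$
*Their sizes are bounded in terms of $m$. A placement extends with the same range and diameter, and with density multiplied by at most $(2m+1)^\ell$.*

*Proof.* Let $K_i=I\otimes\cdots\otimes J\otimes\cdots\otimes I$, with $\ell$ factors and $J$ in position $i$. Put $A_i'=A_i\otimes K_i$ with all degrees lowered by one, and
$$\Phi'(a_1\otimes f_1,\dots,a_\ell\otimes f_\ell)=\Phi(a_1,\dots,a_\ell)\,{\textstyle\int^{\otimes\ell}}f_1\cdots f_\ell .$$
The product lies in $J^{\otimes\ell}$, so $\Phi'$ is a chain map. Cells are pairs $(g,\sigma)$, with $\sigma$ a cell of the cubical grid. For adjacent pairs, the cells $g$ are equal or adjacent and the cells $\sigma$ lie in a common unit cube. This bounds the valence. Place $(g,\sigma)$ at the position of $g$.

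Let $\pi_c$ apply $\int$ to $J$ and $\mathrm{ev}_c$ to every $I$. Let $\iota_c$ insert $\xi_c$ in $J$ and $1$ in every $I$. Then $\pi_c\iota_{c'}=1$, and $\iota_{c'}$ preserves the form. On $K_i$ the map $1+\iota_{c'}\pi_c$ vanishes in cohomology, so it is null-homotopic; this supplies $h_{cc'}$. Each cell survives at most one $\pi_c$ and at most one $\iota_c^T$, and it is then sent to a single cell. ∎

The second operation, subdivision, restores the density. This is the only place where $D>\ell$ is needed.

**Lemma 3.** *Let a system of valence at most $w$ have a placement of range $r$, density $q$ and diameter $L$. Then there is a placed system that retracts onto it, with valence, range, density and cost bounded in terms of $w$ alone. The size of the retraction is at most $C$ and the new diameter is at most $C(L+1)$, where $C=C(w,r,q)$.*

*Proof.* Take an abstract vertex for every cell and every term. Let $V_g$ consist of the cells $g'\succeq g$ and the terms containing such a cell. Let $\Sigma_g$ be the $\ell$-skeleton of the full simplex on $V_g$, and let $\Sigma=\bigcup_g\Sigma_g$. The vertex degrees of $\Sigma$, and the number of $\Sigma_g$ containing any vertex, are bounded in terms of $w$. We have $\Sigma_{g'}\subset\Sigma_g$ for $g'\succ g$. Every nonempty intersection of the $\Sigma_g$ is the $\ell$-skeleton of a simplex, so its reduced homology vanishes below degree $\ell$.

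Now apply the $\lambda$-fold edgewise subdivision [16] to all these complexes, with $\lambda$ to be chosen. Its vertices are the points with barycentric coordinates in $\lambda^{-1}\mathbb Z$, and each coordinate changes by at most $1/\lambda$ along an edge. Let $P_g$ be the cochain complex of the subdivided $\Sigma_g$, with degrees raised by $\deg g$, and put
$$\tau(g\otimes f)=\sum_{g'\in\delta g}g'\otimes f|_{\Sigma_{g'}}.$$
Then $\tau^2=0$ and $d\tau=\tau d$. Since $\ell\ge3$, Lemma 1 applies with $\hat\iota g=g\otimes1$. Moreover $\iota=\hat\iota$, because $\hat h\tau\hat\iota=\hat h\hat\iota\delta=0$.

To transport $\Phi$, we assign to each tuple $\mathbf g=(g_1,\dots,g_\ell)$ of total degree at most $\ell$ a chain $\mu(\mathbf g)$ of dimension $\ell-\deg\mathbf g$ in $\bigcap_i\Sigma_{g_i}$. In degree $\ell$, let $\mu(\mathbf g)$ be the vertex $\mathbf g$ if $\mathbf g$ is a term, and zero otherwise. In lower degrees we solve
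$$\partial\mu(\mathbf g)=\mu(\delta\mathbf g)\tag{2}$$
by downward induction, extending $\mu$ linearly. The right side lies in $\bigcap_i\Sigma_{g_i}$ and has dimension less than $\ell$. It is a reduced cycle: in dimension zero its parity is $\Phi(\delta\mathbf g)=0$, and otherwise its boundary is $\mu(\delta^2\mathbf g)=0$. Hence (2) has a solution. Using the simplicial cup product for a fixed ordering of the vertices, define
$$\Phi'(g_1\otimes f_1,\dots,g_\ell\otimes f_\ell)=\langle f_1\cup\cdots\cup f_\ell,\mu(\mathbf g)\rangle .$$
The Leibniz rule and (2) give $\Phi'(d+\tau)=0$, and setting all $f_i=1$ recovers $\Phi$. Adjacent cells $(g,\sigma)$ and $(g',\sigma')$ have $\sigma,\sigma'$ in a common simplex of the subdivision. The valence is therefore bounded independently of $\lambda$.

It remains to place the cells. Put each term at the position of one of its cells. Divide all positions by $r$ and round them, obtaining $\mathbf n(v)\in\mathbb Z^D$ for each original vertex $v$ of $\Sigma$. Edges now have length $O(1)$.

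Color these vertices properly, with a number of colors depending only on $w$. Choose a point $p_c\in[0,1]^D$ for each color, with all coordinates algebraically independent over $\mathbb Q$. The simplices spanned by the points $\mathbf n(v)+p_{c(v)}$ are nondegenerate, and their shapes come from a finite list determined by $w$. Thus there is $\gamma(w)\in(0,1)$ such that, after moving each vertex by at most $\gamma$, the affine parametrization of every simplex is bi-Lipschitz with a constant depending only on $w$.

Give each vertex a second label $b(v)$, distinct for any two vertices with $|\mathbf n(u)-\mathbf n(v)|\le C_0$. Here $C_0=O(1)$ is large enough to cover all vertices of simplices whose perturbed images can meet one unit ball. The number of labels depends only on $w,r,q$. Choose points $p_{c,b}$ within $\gamma$ of $p_c$, with all their coordinates algebraically independent. Extend $y(v)=\mathbf n(v)+p_{c(v),b(v)}$ affinely over $\Sigma$.

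No $D+1$ pairwise vertex-disjoint original simplices have images with a common point. Otherwise their vertices would have distinct labels, and hence algebraically independent coordinates. Each simplex has dimension at most $D-1$, so further generic points complete it to a hyperplane. The determinant of these $D+1$ hyperplane equations is a nonzero integer polynomial in the coordinates, which excludes a common point.

Up to integer translations, the configurations of simplices meeting a unit ball come from a finite list determined by $w,r,q$. By compactness there is an integer $\lambda(w,r,q)$ such that no ball of radius $1/\lambda$ meets $D+1$ vertex-disjoint simplices. Among the simplices meeting such a ball, a maximal vertex-disjoint family has at most $D(\ell+1)$ vertices, and every other simplex contains one of them. The number of simplices meeting the ball is therefore bounded in terms of $w$.

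Use this $\lambda$ for the subdivision, and place $(g,\sigma)$ at $\lambda y(v)$ for a vertex $v$ of $\sigma$. The upper Lipschitz bound controls the range. The lower one controls the number of cells that each simplex contributes to a unit ball. Both depend only on $w$. ∎

The third operation restores the valence.

**Lemma 4.** *For every system of valence at most $w$, there is a system of valence at most $w_0=\ell(\ell+1)5^{\ell(\ell+1)}$ that retracts onto it, with size bounded in terms of $w$. A placement extends with the same diameter, and with range and density multiplied by factors depending only on $w$.*

*Proof.* Assign colors $c(g)\in\{1,\dots,N\}$, with $N=N(w)$, so that distinct cells within graph distance $4\ell+2$ have different colors. Use $I$ and $J$ for the path of length $N$. For $\deg g=j$ set
$$P_g=J^{\otimes j}\otimes\mathbb F_2\otimes I^{\otimes(\ell-j)},$$
with slots numbered $0,\dots,\ell$. Its cohomology is a single class of degree $j$. We regard the factor $\mathbb F_2$ as the vertex $c(g)$.

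Temporarily enlarge every $J$ to $I$. Let $\theta_c$ be the indicator of the vertices $\ge c$. For a path $\gamma=(g_j,\dots,g_k)$ with $k>j$, $\deg g_s=s$ and $g_{s+1}\in\delta g_s$, define a map $\tau_\gamma$ from the patch of $g_j$ to that of $g_k$ by
$$1\mapsto\xi_{c(g_j)}\ \text{ in slot }j,\qquad f\mapsto\theta_{c(g_s)}f\ \text{ in slots }j<s<k,\qquad \mathrm{ev}_{c(g_k)}\ \text{ in slot }k,$$
and by the identity elsewhere. Since $d(\theta_cf)+\theta_c\,df=\xi_cf=\mathrm{ev}_c(f)\,\xi_c$, we have
$$d\tau_\gamma+\tau_\gamma d=\sum_{j<s<k}\tau_{(g_s,\dots,g_k)}\tau_{(g_j,\dots,g_s)}.$$
Hence $\tau=\sum_\gamma\tau_\gamma$ satisfies $(d+\tau)^2=0$.

The map $\tau$ also preserves the original spaces $\bigoplus_gP_g$. Only the intermediate slots $s$ need checking. At vertex $0$ every $\theta_c$ vanishes. At vertex $N$ every $\theta_c$ equals one, so paths differing only in $g_s$ cancel, because $\delta^2=0$. Paths of length one send distinguished classes to distinguished classes. Lemma 1 thus turns each $A_i$ into a complex $B_i$ with a retraction whose map $\pi$ is a chain map in all degrees.

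The algebra $\Omega=I^{\otimes(\ell+1)}$ acts on $B_i$ by right multiplication, using $\mathrm{ev}_{c(g)}$ on the factor $\mathbb F_2$. Each of the three maps defining $\tau_\gamma$ commutes with this action, so $B_i\otimes\Omega\to B_i$ is a chain map. Set $A_i'=\Omega\otimes\cdots\otimes B_i\otimes\cdots\otimes\Omega$, with $\ell$ factors and $B_i$ in position $i$. For $a_i=f_{i1}\otimes\cdots\otimes b_i\otimes\cdots\otimes f_{i\ell}$ define
$$\Phi'(a_1,\dots,a_\ell)=\Phi\Big(\pi\big(b_1\textstyle\prod_{i\ne1}f_{i1}\big),\dots,\pi\big(b_\ell\prod_{i\ne\ell}f_{i\ell}\big)\Big),$$
with products in increasing order of $i$. This is a composition of chain maps. Each factor $\Omega$ retracts onto its constants, and the resulting retraction of $A_i'$ onto $A_i$ preserves the form.

A cell of $A_i'$ is a pair $(g,\sigma)$, where $\sigma$ is a cell of the grid $[0,N]^{\ell(\ell+1)}$ whose coordinate $(i,\deg g)$ is the vertex $c(g)$. By the formulas for $\tau$ and $\Phi'$, an adjacent cell $(g',\sigma')$ has $\sigma'$ in a common unit cube with $\sigma$, and $g'$ within distance $2\ell+1$ of $g$. There are at most $5^{\ell(\ell+1)}$ choices of $\sigma'$, and $\ell(\ell+1)$ choices for the complex and degree of $g'$. These determine $c(g')$, and hence $g'$. The valence is therefore at most $w_0$. Place $(g,\sigma)$ at the position of $g$. ∎

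We now iterate Lemmas 2, 3 and 4, in that order. The constants are chosen as follows. Starting from valence $w_0$, the valence after thickening is independent of $m$. So are the range and density after subdivision, whatever they were before. A full round therefore ends with valence at most $w_0$, range at most $r_0$ and density at most $q_0$, and its last two operations have combined cost at most $\kappa$, where $r_0,q_0,\kappa$ do not depend on $m$. We fix $m=2\ell\kappa$. Finally we fix the $\lambda$ that Lemma 3 requires for a thickened system with these parameters. The same constants then serve in every round.

In the initial system each $A_i$ is a single 1-cell at the origin, and $\Phi$ is the product of the $\ell$ bits. After $n$ rounds the system fits in a cube of side $L=\Lambda^n$, for a constant $\Lambda$. Each $A_i$ encodes one qubit, and on cocycles $\Phi$ is still the product of the logical bits.

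To obtain single-qubit gates we use the parity identity behind the small color codes of Ref. [17]. For every term $\mathbf g$ made of 1-cells and every nonempty $S\subset\{1,\dots,\ell\}$, add a nearby qubit that stores $(Qa)_{\mathbf g,S}=\sum_{i\in S}a_i(g_i)$. Explicitly, the new complex has
$$x\mapsto(\delta x,Q\delta x),\qquad(a,y)\mapsto(\delta a,\,y+Qa).$$
It retracts to $\bigoplus_iA_i$ with cost at most $\ell$: let $\pi$ forget the new cells, let $\iota a=(a,Qa)$, and let $h$ send each new check to its qubit. This is our code.

Let $U$ apply $R_\ell^{(-1)^{|S|-1}}$ to the qubit $(\mathbf g,S)$, and write $U|e\rangle=u(e)|e\rangle$ in the computational basis. Expanding $\prod_i(1-(-1)^{a_i})$ gives the integer identity
$$\sum_{S\ne\emptyset}(-1)^{|S|-1}\Big(\bigoplus_{i\in S}a_i\Big)=2^{\ell-1}a_1\cdots a_\ell .$$
Thus $u=(-1)^\Phi$ on cocycles, which proves (a).

This invariance is local. There is a constant $r_1$ such that, for every 0-cell $x$,
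$$u(e+\delta x)=u(e)\quad\text{if }\delta e\text{ vanishes within distance }r_1\text{ of }x.\tag{3}$$
Indeed, take $x\in A_1$, say. If the nearby parity checks hold, the ratio of the two phases is $(-1)^{\Phi(\delta x,a_2,\dots,a_\ell)}$. The exponent equals $\sum_{j>1}\Phi(x,\dots,\delta a_j,\dots)$, which involves only checks adjacent to $x$. With $\Pi_\alpha$ the projector onto check $\alpha$ being satisfied, put
$$H=\sum_\alpha(1-\Pi_\alpha),\qquad H'=\sum_z(1-\Pi_z)+\sum_x\Big(1-\Pi_x\prod_{\mathrm{dist}(z,x)\le r_1}\Pi_z\Big).$$
Dressing checks with such zero-flux projectors is a standard device in lattice gauge theory. By (3), $[U,H']=0$.

On the thermal side, we first need a decoder. Call the final complex $C_n$, and for $k<n$ let $C_k$ be $\bigoplus_iA_i$ after $k$ rounds, restricted to degrees $0,1,2$. Fixing $c'=1$, we have retractions $(\pi_c,\iota,h_c)$ from $C_k$ to $C_{k-1}$ with
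$$\frac1m\sum_c|\pi_cv|\le\frac{|v|}2.\tag{4}$$
Their sizes, and the row and column weights of $\delta$, are bounded by a constant $\Gamma\ge2$. The transposed complexes have the same properties, so it suffices to treat $X$ errors. Choosing a halving $c$ at each level shows that every 1-cocycle of $C_n$ of weight less than $2^n$ is a coboundary.

Join two cells of this tower if a matrix element of $\delta,\pi_c,\iota$ or $h_c$ connects them. Let $G$ be the graph on the 2-cells of all levels in which two are neighbors if they are at most four such steps apart. It has $O(L^D)$ vertices and bounded degree $\Delta$.

Given a syndrome $s_n=s\in\operatorname{im}\delta$, the decoder descends through the levels. It splits $s_k$ into its $G$-connected components $K$. For each it picks the least $c=c(K)$ with $|\pi_cK|\le|K|/2$, which exists by (4), and sets
$$s_{k-1}=\sum_K\pi_{c(K)}K,\qquad b_k=\sum_Kh_{c(K)}K .$$
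By (1), the operator $1+\iota\pi_c+\delta h_c$ annihilates $\operatorname{im}\delta$. It moves cells by at most two steps, so its values on distinct components have disjoint supports. It therefore annihilates each component:
$$K=\iota\pi_cK+\delta h_cK\quad\text{for every }c.\tag{5}$$
Hence $s_k=\iota s_{k-1}+\delta b_k$. Applying $\pi_1$ shows that $s_{k-1}\in\operatorname{im}\delta$, so the descent can continue. Since $s_0=0$, the correction $b(s)=\sum_k\iota^{n-k}b_k$ has syndrome $s$. The decoded value of a configuration $e$ is $F(e)=[e+b(\delta e)]\in\mathbb F_2^\ell$.

Call the components $W$ of the history $\bigcup_ks_k$ *clusters*. Each $K$ lies in one cluster together with $\pi_{c(K)}K$. By (5), $b(s)=\sum_Wb_W$ with $\delta b_W=s\cap W$. We also have
$$|s_k\cap W|\le2^{k-n}|s\cap W|,\qquad|W|\le2|s\cap W|.\tag{6}$$
Call $s$ *$j$-sparse* if $|s\cap W|<|W|/8$ for every $G$-connected set $W$ with $|W|\ge2^j$. Put $a=\log_2(16\Gamma)$.

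**Lemma 5.** *Let $s=\delta e$ be $j$-sparse, with $1\le j\le n/a$. Then $|b_W|\le2^{aj}$ for every cluster, and $F(e+v)=F(e)$ whenever $|v|\le2^j/(4\Gamma)$.*

*Proof.* By (6) and sparseness, every cluster has fewer than $2^j$ cells. It then occupies only levels $k>n-j$, so $|b_W|\le(2\Gamma)^j\le2^{aj}$.

Now run the decoder on both $s$ and $s'=s+\delta v$, and consider the components $W$ of the union of the two histories. If $W$ misses $\delta v$, the two runs agree on $W$, by induction on the level. In any case (6) gives
$$|W|\le2|s\cap W|+2|s'\cap W|\le4|s\cap W|+2|\delta v|.$$
If $|W|\ge2^j$, sparseness would imply $|W|<4|\delta v|\le2^j$, a contradiction. So the runs differ on at most $2^j$ components, each with fewer than $2^j$ cells. The cocycle $v+b(s)+b(s')$ then has weight at most $2^j+2(4\Gamma)^j<2^{aj}\le2^n$, and is a coboundary. ∎

From now on let $j=\lfloor n/a\rfloor$. A syndrome of weight less than $2^j/8$ is $j$-sparse. Thus $F$ is constant along any sequence of single-qubit errors that stays below this energy. The energy barrier is at least $2^j/8$, which grows as a power of $L$.

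As for entropy, thermal syndromes are sparse with overwhelming probability.

**Lemma 6.** *There is a constant $\beta_0$ such that, for $\beta\ge\beta_0$ and either Hamiltonian, the Gibbs probability $\epsilon_k$ that one of the two syndromes fails to be $k$-sparse is at most $O(L^D)\exp(-2^k)$.*

*Proof.* The joint syndromes $s$ form a linear space, and all have the same degeneracy. Both energies have the form $E(s)=\#\{\alpha:s|_{N_\alpha}\ne0\}$, for sets of checks $N_\alpha\ni\alpha$ of size at most a constant $\nu$. Fix a set $S$ of checks and let $N_S=\bigcup_{\alpha\in S}N_\alpha$. The function
$$f(s)=\prod_{\alpha\notin S}\Big(\mathrm e^{-\beta}+(1-\mathrm e^{-\beta})\,\mathbf 1[s|_{N_\alpha}=0]\Big)$$
is a nonnegative combination of indicators of subspaces. Imposing $s|_{N_S}=0$ reduces the cardinality of a subspace by a factor of at most $2^{\nu|S|}$. Therefore
$$\sum_{s\supset S}\mathrm e^{-\beta E(s)}\le\mathrm e^{-\beta|S|}\sum_sf(s)\le p^{|S|}\sum_{s|_{N_S}=0}f(s)\le p^{|S|}\sum_s\mathrm e^{-\beta E(s)},$$
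where $p=2^\nu\mathrm e^{-\beta}$.

The graph $G$ has at most $|G|(\mathrm e\Delta)^\omega$ connected sets of size $\omega$. Each has at least $\omega/8$ violated checks with probability at most $2^\omega p^{\omega/8}$. Choose $\beta_0$ so that $2\mathrm e\Delta p^{1/8}\le1/\mathrm e$, and sum over $\omega\ge2^k$. ∎

The passage to storage times follows Refs. [3,10]. Define $\bar Z_i|e\rangle=(-1)^{F_i(e)}|e\rangle$, and define $\bar X_i$ in the conjugate basis using the transposed decoder. These are logical Pauli operators multiplied by signs that depend only on the syndrome. They obey the Pauli relations and commute with all checks, and so define the factorization in the theorem. The first factor is read by measuring the checks and applying the corrections.

Let $\mathcal P$ project onto the states in which both syndromes are $j$-sparse, and let $O$ be any product of the $\bar X_i$ and $\bar Z_i$. Expanding an operator $Y$ in Pauli operators and using Lemma 5 gives
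$$[O,Y]\,\mathcal P=0\quad\text{if }Y\text{ acts on at most }2^j/(4\Gamma)\text{ qubits}.\tag{7}$$
Apply this to $Y_a$ and $Y_a^\dagger Y_a$. Since $O$ commutes with the Hamiltonian, $\mathcal L^*(O)\mathcal P=0$.

Write $\|Y\|_\beta^2=\mathrm{tr}(\rho_\beta Y^\dagger Y)$. By the Kadison–Schwarz inequality, the adjoint of any channel that fixes $\rho_\beta$ is a contraction in this norm. Hence
$$\|\mathrm e^{t\mathcal L^*}O-O\|_\beta\le t\,\|\mathcal L^*(O)(1-\mathcal P)\|_\beta\le2t\sqrt{\epsilon_j}\sum_a\|Y_a\|^2.\tag{8}$$
Since $\rho\otimes\sigma_\beta\le2^\ell\rho_\beta$, we also have $|\mathrm{tr}[(\rho\otimes\sigma_\beta)Y]|\le2^{\ell/2}\|Y\|_\beta$. Summing over the $4^\ell$ logical Pauli operators and using Lemma 6 proves (b), and the same storage bound for $H'$.

Finally we turn to the gate at positive temperature, with $\rho_\beta$ now the Gibbs state of $H'$. The operator $\bar U\otimes1$ is diagonal, with entries $u(e+b(\delta e))$. The discrepancy $V=U(\bar U\otimes1)^{-1}$ therefore has entries $u(e)/u(e+b(\delta e))$. We show that it almost commutes with every $O$.

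Let $j'=\lfloor j/(2a)\rfloor$. Fix a $j'$-sparse syndrome $s$ of the $Z$ checks, with projector $\mathcal Q_s$ and clusters $W_1,W_2,\dots$. There are $O(L^D)$ clusters. Put $e_k=e+b_{W_1}+\cdots+b_{W_k}$, and let $V_k$ be the diagonal unitary with entries $u(e_{k-1})/u(e_k)$. Then $V\mathcal Q_s=\prod_kV_k\,\mathcal Q_s$.

Because $U$ is a product of single-qubit gates, $V_k$ acts only on $b_{W_k}$. By Lemma 5 this set has at most $2^{j/2}$ qubits, so (7) applies to $V_k$ for large $n$.

Moreover, $V_k$ commutes with $H'\mathcal Q_s$. In this sector, the only nonconstant terms of $H'$ are those for which $x$ is farther than $r_1$ from $s$. Since $\delta e_k\subset s$ for all $k$, equation (3) shows that $V_k$ commutes with these terms. Expanding the commutator of $O$ with the product now gives
$$\|[O,V]\mathcal Q_s\|_\beta\le\sum_k\|[O,V_k]\mathcal Q_s\|_\beta\le O(L^D)\,\|(1-\mathcal P)\mathcal Q_s\|_\beta .$$
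We square and sum over $s$, using $\|[O,V]\|\le2$ for the syndromes that are not $j'$-sparse. Since $\bar U\otimes1$ commutes with $\rho_\beta$, we obtain
$$\|U^\dagger OU-\bar U^\dagger O\bar U\|_\beta^2=\|[O,V]\|_\beta^2\le O(L^{2D})\,\epsilon_j+4\epsilon_{j'}.\tag{9}$$

Both $U$ and the bath fix $\rho_\beta$, so their adjoint actions are contractions. The ideal evolution maps logical operators to logical operators of the same norm. The errors (8) and (9) therefore add along any sequence of gates and waiting periods, up to a constant from expanding in Pauli operators. Since $2^{j'}\ge2^{n/(2a^2)-2}$ and $L=\Lambda^n$, Lemma 6 proves (c) for any $\eta<1/(2a^2\log_2\Lambda)$. This completes the proof of the theorem. ∎

Several questions remain. We have not optimized $\eta$ or $\beta_0$, and the codes are not translation invariant. It would be interesting to know how closely the lifetime exponents of Ref. [6] can be approached in the presence of a non-Clifford gate. The theorem concerns storage and the action of the gate on thermally encoded states; a complete passive computer would also need state preparation and a scalable way to couple many blocks. Finally, the lower bound of Ref. [8] is specific to stabilizer codes, and it is open whether some other kind of three-dimensional system can combine self-correction with a locality-preserving non-Clifford gate.
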